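\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}{Remark}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\TT{\mathbb{T}}
\def\e{\mathrm{e}}
\def\bfe{\mathbf{e}}
\def\cone{\mathcal{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Nearest Complex Singularities of Solutions\\ of Nonlinear Parabolic PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the complex singularities nearest to the real domain for arbitrary periodic solutions of a class of non-integrable parabolic equations. The class contains the Kuramoto--Sivashinsky, Swift--Hohenberg, Cahn--Hilliard and polynomial reaction--diffusion equations, in any dimension. For an equation of order $m$, and for all times outside a closed set of Hausdorff dimension at most $1/m$, each of these singularities lies on a smooth complex hypersurface, along which the solution has the expansion predicted by dominant balance. There is no restriction on the initial data or on the size of $t$. In one dimension this proves the form of the spectrum assumed in the analyticity strip method. For instance, for
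$$u_t+uu_x+u_{xx}+u_{xxxx}=0$$
the Fourier coefficients of every nonconstant solution are, at such times, asymptotic to a finite sum of terms $60\,ik^2\e^{-ikz_*(t)}$.
\end{abstract}

\section{Introduction}

A solution of a parabolic equation with polynomial nonlinearity is analytic at positive times, and its singularities in complex space govern the decay of its Fourier coefficients. The analyticity strip method \cite{SSF}, surveyed in \cite{CGSS}, assumes that the singularities nearest to the real axis are isolated and of power type. The power is usually predicted by dominant balance. The assumption can be checked when there is a solution formula, as for Burgers' equation. For a non-integrable equation it is not evident why the boundary of the strip should carry isolated singularities at all.

Costin and Tanveer \cite{CT} drew attention to the lack of rigorous methods for this problem. They treated the modified Harry-Dym equation with initial value $y^{-1/2}$ for small $t$, by proving that an expansion in powers of $t^{7/9}$ converges in an annular region about a distant singularity of a leading order ODE. Small time descriptions for other equations have been found by matched asymptotics and computation; see \cite{FKW,GDM} and the references there.

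The other rigorous results we know of are of three kinds. Solutions having the expansions of Weiss, Tabor and Carnevale \cite{WTC} along a prescribed surface can be constructed \cite{KS,Ko}, but this does not say which singularities a given solution has. A solution extends across a noncharacteristic surface if it is assumed to grow more slowly than a critical rate \cite{Ko,LT}; this generalizes Zerner's linear theorem \cite{Ze}. Finally, local holomorphic solutions of soliton equations are meromorphic in the space variable \cite{Do}. Even for ODEs, classification results concern mainly equations of order at most two \cite{FH}, or solutions assumed to be meromorphic \cite{Er}.

Our aim is to classify the nearest singularities of \emph{every} periodic solution, for a class of equations that includes the standard models of pattern formation. There are four steps. (i) The width of the region of analyticity is superharmonic in \emph{complex} time, and so it obeys a one-sided H\"older bound outside a small set of times. (ii) At the remaining times, rescaling about a boundary point produces a solution of an ODE that is holomorphic in a half-plane. (iii) Although this ODE need not be integrable, its half-plane solutions are pure powers. (iv) A solution of the PDE that is close to a pure power on one scale has an exact singularity nearby.

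Consider, for $z\in\CC^n$, the equation
\begin{equation}\label{pde}
u_t=A(\partial)u+N[u]+F[u],
\end{equation}
with constant complex coefficients. Here $A$ is a homogeneous polynomial of degree $m\ge2$, and $N$ has one of two forms:
\begin{itemize}
\item[(I)] $N=B(\partial)(u^q)$, with $q\ge2$ and $B$ homogeneous of degree $m-r$, $1\le r\le m$. We put $l=0$.
\item[(II)] $N=B(\nabla u)$, with $B$ a quadratic form and $m\ge3$. We put $q=2$, $r=m-1$ and $l=1$.
\end{itemize}
We assume that $A$ and $B$ do not vanish on $\RR^n\setminus\{0\}$, and that
\begin{equation}\label{range}
r\le3,\qquad\text{or}\qquad r=4\ \text{ and }\ q\le5.
\end{equation}
Let $p=r/(q-1)-l>0$ and give $\partial^\alpha u$ the weight $p+|\alpha|$. Then $A(\partial)u$ and $N[u]$ have weight $p+m$. The remainder $F$ is any polynomial of degree less than $q$ in $u$ and its space derivatives, all of whose monomials have weight less than $p+m$. In the following examples $f$ is any polynomial of degree $q\ge2$.
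\begin{center}
\begin{tabular}{llcc}
 & & $m$ & $p$\\ \hline
reaction--diffusion & $u_t=\Delta u+f(u)$ & 2 & $2/(q-1)$\\
conservation law & $u_t+f(u)_x=u_{xx}$ & 2 & $1/(q-1)$\\
Cahn--Hilliard & $u_t=-\Delta(\Delta u-f(u))$ & 4 & $2/(q-1)$\\
Swift--Hohenberg, $q\le5$ & $u_t=-(1+\Delta)^2u+f(u)$ & 4 & $4/(q-1)$\\
Kuramoto--Sivashinsky & $u_t+uu_x+u_{xx}+u_{xxxx}=0$ & 4 & 3\\
the same, any $n$ & $u_t+\frac12\nabla u\cdot\nabla u+\Delta u+\Delta^2u=0$ & 4 & 2
\end{tabular}
\end{center}
The function $a(\nu\cdot z)^{-p}$, $a\ne0$, balances the terms of top weight when
\begin{equation}\label{coef}
\big[(-p)^l a\big]^{q-1}=(-1)^{r+1}(p+l)_r\,\frac{A(\nu)}{B(\nu)},
\end{equation}
where $(s)_r=s(s+1)\cdots(s+r-1)$.

\begin{Definition}\label{defP}
Take affine coordinates $\zeta=\nu\cdot(z-z_0)$ and $z'\in\CC^{n-1}$ centered at $z_0$, and put $w=(z',t-t_0)$. Suppose that $u$ is holomorphic near a segment $\{0<\zeta\le\varepsilon,\ w=0\}$. We call $(z_0,t_0)$ an \emph{ordinary point} if $u$ continues, as a function of $(z,t)$, along the closed segment. We call it a \emph{Painlev\'e point} if there is a holomorphic function $\sigma(w)$, with $\sigma(0)=0$, such that $u$ continues from the segment to a sector
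$$0<|\xi|<\rho,\quad|\arg\xi|<2\pi,\quad|w|<\rho,\qquad\text{where }\ \xi=\zeta-\sigma(w),$$
and has there, uniformly as $\xi\to0$, an asymptotic expansion
\begin{equation}\label{psi}
u\sim\xi^{-p}\Big(a(w)+\sum_{\lambda\in\Lambda}\xi^\lambda P_\lambda(\log\xi;w)\Big).
\end{equation}
Here $a(w)$ is a holomorphic root of (\ref{coef}) with $\nu$ replaced by $\nabla_z\xi$, and the $P_\lambda$ are polynomials with coefficients holomorphic in $w$. The set $\Lambda\subset\{\Re\lambda>0\}$ depends only on the equation, and has finitely many elements in each half-plane $\Re\lambda<s$.
\end{Definition}

Let $\TT$ be the quotient of $\RR^n$ by a lattice and $I$ an open interval. For $u$ on $\TT\times I$, put $\hat u_k(t)=(2\pi)^{-n}\int_\TT u\,\e^{-ik\cdot x}dx$. Let $\delta(t)$ be the largest $\delta$ such that $u(\cdot,t)$ is holomorphic in the tube $|\Im z|<\delta$ (Euclidean norm). At a boundary point $z_0$, with $\Im z_0=\delta\bfe$ and $|\bfe|=1$, we take $\nu=i\bfe$, and we let $z'$ be the components of $z-z_0$ in a real orthonormal basis of $\bfe^\perp$. The segment of Definition \ref{defP} is then part of the \emph{vertical segment} from $\Re z_0$ to $z_0$.

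\begin{Theorem}\label{T1}
Let $u$ be a real-analytic solution of (\ref{pde}) on $\TT\times I$ that is not independent of $x$. There is a relatively closed set $E\subset I$, of Hausdorff dimension at most $1/m$, with the following properties. The function $\delta$ is finite and locally Lipschitz on $I\setminus E$. If $t_0\in I\setminus E$ and $|\Im z_0|=\delta(t_0)$, then $(z_0,t_0)$ is either an ordinary point or a Painlev\'e point, and the second case occurs for at least one $z_0$.

If the equation is parabolic, that is $\Re A(ik)<0$ for real $k\ne0$, then every smooth solution on $\TT\times I$ is real-analytic.
\end{Theorem}

\begin{Corollary}\label{C1}
Let $t\in I\setminus E$ and $\delta=\delta(t)$.

(a) As $d\to0^+$, $d^p\max_{|\Im z|\le\delta-d}|u(z,t)|$ tends to the maximum of $|a|$ over the singular points with $|\Im z|=\delta$, where $a$ solves (\ref{coef}) with $\nu=i\bfe$. For the equations in the table this limit does not depend on the solution.

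(b) Let $n=1$ and let $u$ be real. Modulo the period, the singular points on $\Im z=-\delta$ form a finite nonempty set $\mathcal Z$, and each of them moves analytically in $t$. As $k\to+\infty$,
\begin{equation}\label{spec}
\hat u_k=\frac{k^{p-1}}{\Gamma(p)}\sum_{z_*\in\mathcal Z}a_*\e^{-ikz_*}+O\big(k^{p-1-\gamma}\e^{-\delta k}\big),
\end{equation}
where each $a_*$ solves (\ref{coef}) with $\nu=-i$, and $\gamma>0$ depends only on the equation.

(c) For the one-dimensional Kuramoto--Sivashinsky equation,
$$\hat u_k=i\Big(60k^2-\frac{60}{19}\Big)\sum_{z_*\in\mathcal Z}\e^{-ikz_*}+O\big(k^{-9/2}\e^{-\delta k}\big).$$
\end{Corollary}

The sum in (\ref{spec}) does not degenerate: the mean over $k$ of the squared modulus of $\sum a_*\e^{-ik\Re z_*}$ is $\sum|a_*|^2>0$.

The same method reaches the other sheets. The next result requires neither periodicity nor parabolicity, and it applies also to the generalized KdV and Kawahara equations.

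\begin{Theorem}\label{T2}
Let $n=1$, let $u$ be a germ of a holomorphic solution of (\ref{pde}), and let $\mathcal R$ be the Riemann domain over $\CC^2$ of all its continuations. There is a set $E'\subset\CC$, of Hausdorff dimension at most $1/m$, such that the following holds for $t\notin E'$. Starting at a point of $\mathcal R$ over $t$, continue $u(\cdot,t)$ in $z$ along any path to a point of $\QQ+i\QQ$. The resulting Taylor series has only finitely many singularities on its circle of convergence, and all are Painlev\'e points. In particular every singularity of $u(\cdot,t)$, on any sheet, is a Painlev\'e point or a limit of such points.
\end{Theorem}

\begin{Remark}
Exceptional times do occur. Let $\phi=\frac92+4\e^{-t}\cos x+\frac12\e^{-4t}\cos2x$. Then $u=-2\phi_x/\phi$ solves $u_t+uu_x=u_{xx}$ for small $|t|$. Since $\phi(x,0)=(2+\cos x)^2$, two poles collide at $t=0$, and the residue there is $-4$ instead of the value $-2$ given by (\ref{coef}). We do not know whether $E$ can be uncountable.
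\end{Remark}

\begin{Remark}
Some restriction on $N$ is needed. The Eisenstein series gives a solution $\pi iE_2(x+i)$ of Chazy's equation, and hence a complex periodic steady solution of $u_t=-(u_{xxx}-2uu_{xx}+3u_x^2)_x$. This equation has the same weight structure, with $p=1$, but the line $\Im z=-1$ is a natural boundary. Within our class, the computations of \cite{TF} indicate natural boundaries further out in the plane, so the limits in Theorem \ref{T2} should be expected.
\end{Remark}

\begin{Remark}
The results do not cover systems, or quasilinear equations such as the two considered in \cite{CT}. We prove that (\ref{psi}) is asymptotic and do not discuss its convergence. The formal Kuramoto--Sivashinsky expansion is well known \cite{CM}; what is new is that every solution obeys it.
\end{Remark}

Both theorems are deduced from the following key lemma, which makes no assumption on the growth of $u$. In the coordinates of Definition \ref{defP}, with $t_0=0$ and $K\ge1$, let
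$$g=\Re\zeta-K^{-1}\big(|\Im\zeta|+|z'|+|t|^{1/m}\big),\qquad \cone(K,\varepsilon)=\{g>0,\ \Re\zeta<\varepsilon\}.$$

\begin{Lemma}\label{key}
Let $A(\nu)B(\nu)\ne0$. Suppose that a solution $u$ of (\ref{pde}) is holomorphic in an open set which, for every $K$, contains some $\cone(K,\varepsilon)$. Then the origin is an ordinary point or a Painlev\'e point.
\end{Lemma}

Its proof is completed at the end of \S4. The theorems are proved in \S5, and step (iii) is carried out in the Appendix. The general scheme of rescaling, a Liouville theorem and iteration over scales is borrowed from real regularity theory; compare \cite{GK,CKN}.

\section{Proofs}

In \S\S2--4 we take $z=(\zeta,z')$, so that $\nu=(1,0,\dots,0)$, and we use maximum norms. Put $p_0=p+l$ and $j=m-r-l$. A function $U(\nu\cdot z)$ satisfies $A(\partial)u+N[u]=0$ exactly when
\begin{equation}\label{ode}
A(\nu)U^{(m)}+B(\nu)\big((U^{(l)})^q\big)^{(j)}=0.
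\end{equation}
We call this the \emph{profile equation}. The restriction (\ref{range}) is used only for the next lemma, which is proved in the Appendix.

\begin{Lemma}\label{Lode}
Let $A(\nu)B(\nu)\ne0$.

(a) Suppose that a solution of (\ref{ode}) is holomorphic in $\Re\zeta>0$ and satisfies $|U|\le C(\Re\zeta)^{-p}$. Then $U=0$, or $U=a(\zeta+c)^{-p}$ with $\Re c\ge0$ and $a$ a root of (\ref{coef}).

(b) Up to a nonzero factor, the linearization of (\ref{ode}) at $a\zeta^{-p}$ is the Euler equation $\Pi(\zeta\partial_\zeta)(\zeta^pZ)=0$, where $\Pi$ is a polynomial of degree $m$ independent of $\nu$ and $a$. One root of $\Pi$ is $-1$, and the other $m-1$ roots have positive real part.
\end{Lemma}

Let $\gamma_0>0$ be such that every monomial of $F$ has weight at most $p+m-\gamma_0$. We fix $\gamma>0$ such that $2\gamma$ is less than $1/2$, than $\gamma_0$, and than the real part of each root of $\Pi$ other than $-1$.

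We shall solve (\ref{pde}) in the $\zeta$ direction. Consider Cauchy problems
\begin{equation}\label{ck}
\partial_\xi^mv=\sum_i c_i(W)M_i[v],\qquad\big(\partial_\xi^kv(1,W)\big)_{k<m}=y(W),\qquad W\in\CC^n.
\end{equation}
The $M_i$ form a fixed finite list of monomials in the derivatives $\partial_\xi^k\partial_W^\beta v$ with $k<m$ and $k+|\beta|\le m$. Let $X\ni1$ be a closed disc, or a closed rectangle in the variable $\log\xi$.

\begin{Lemma}\label{Lck}
Suppose that, for some constant $(c^*,y^*)$, problem (\ref{ck}) has a solution $v^*(\xi)$ holomorphic near $X$. There are $L,\eta,C>0$ such that, if $(c,y)$ is holomorphic and within $\eta$ of $(c^*,y^*)$ in $|W|<L$, the solution is holomorphic near $X\times\{|W|\le1\}$. Two such solutions satisfy, on that set,
$$|v-\tilde v|\le C\sup_{|W|<L}\big(|c-\tilde c|+|y-\tilde y|\big).$$
\end{Lemma}

\begin{proof}
Let $\xi_0\in X$, and suppose that the coefficients and the Cauchy data at $\xi_0$ are within $1$ of those of $v^*$ in $|W|<L'$, where $L'\ge2$. By the Cauchy--Kovalevskaya theorem the solution is holomorphic and bounded in $|\xi-\xi_0|<2d$, $|W|<L'-1$. Both $d>0$ and the bound are independent of $\xi_0$ and $L'$. The solution depends holomorphically on parameters. Joining two problems by a complex line and using the Schwarz lemma, we obtain the Lipschitz estimate for problems within $1/2$ of that of $v^*$. By Cauchy's formula it holds also for the $\xi$-derivatives in $|\xi-\xi_0|\le d$.

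Each point of $X$ is reached from $1$ in a bounded number of such steps, along a straight segment in $\xi$ or in $\log\xi$. Take $L$ larger than this number plus two, and $\eta$ small.
\end{proof}

\section{Estimates on the solution in the domain $\cone(K,\varepsilon)$}

In this section and the next, $u$ is as in Lemma \ref{key}. The main point here is that the growth rate predicted by dominant balance holds automatically, with a constant independent of $K$.

\begin{Lemma}\label{Lbound}
There is $K_0$, depending only on the equation, such that for $K\ge K_0$ we have $\limsup g^p|u|\le K_0$ as $(\zeta,w)\to0$ in $\cone(K,\varepsilon)$.
\end{Lemma}

\begin{proof}
Take $\varepsilon\le1$ so small that $u$ is holomorphic in $\cone(2K,2\varepsilon)$. This set contains the closure of $\cone(K,\varepsilon)$, except for the origin. For $\eta\ge0$ put $d=g-\eta$ and $\cone^\eta=\cone(K,\varepsilon)\cap\{d>0\}$. We claim that if $S\ge1$ and $|u|\le Sd^{-p}$ in $\cone^\eta$, then
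\begin{equation}\label{boot}
|u|\le CS\big(K^{-1}+S^{-1}\big)^{1/q}d^{-p}+T\quad\text{in }\cone^\eta.
\end{equation}
Here $C$ depends only on the equation, and $T$ depends on $u,K,\varepsilon$ but not on $\eta$ or $S$.

Where $\Re\zeta\ge\varepsilon/2$, $u$ and its derivatives of order at most $m$ are bounded by such a $T$. About a point of $\cone^\eta$ with $\Re\zeta\le\varepsilon/2$, take the polydisc with radii $d/8$ in $\zeta$, $Kd/8$ in $z'$, and $(Kd/8)^m$ in $t$. It lies in $\cone^\eta$, and on it $g-\eta\ge d/2$. By Cauchy's estimates, each $\zeta$-derivative therefore costs a factor $C/d$, each $z'$-derivative a factor $C/(Kd)$, and the $t$-derivative a factor $C/d^m$.

Now $N[u]$ equals $B(\nu)\partial_\zeta^j\big((\partial_\zeta^lu)^q\big)$ plus terms containing a $z'$-derivative. All other terms of (\ref{pde}) have degree at most $q-1$. Since $d\le1$, it follows that
$$\big|\partial_\zeta^j\big((\partial_\zeta^lu)^q\big)\big|\le CS^q\big(K^{-1}+S^{-1}\big)d^{-p-m}.$$
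Along the positive $\zeta$ direction, $d$ increases at unit rate. Integrate $j$ times in this direction, up to $\Re\zeta=\varepsilon/2$, noting that $p+m-j=q(p+l)$. Then take the $q$-th root and integrate $l$ more times. This gives (\ref{boot}).

Choose $K_0\ge1$ with $C(2/K_0)^{1/q}\le1/2$, and let $K\ge K_0$. For $\eta>0$ the number $S=\sup_{\cone^\eta}d^p|u|$ is finite. If $S\ge K_0$, then (\ref{boot}) gives $S\le S/2+T$. Hence $S\le\max(K_0,2T)$ for all $\eta>0$, and $S_0=\limsup g^p|u|$ is finite. If $S_0>K_0$, decrease $\varepsilon$ so that $|u|\le\frac32S_0g^{-p}$ in $\cone(K,\varepsilon)$. Then (\ref{boot}) with $\eta=0$ gives $S_0\le\frac34S_0$, which is impossible.
\end{proof}

For $0<s\le1$ define
$$u_s(\zeta,z',t)=s^pu(s\zeta,sz',s^mt).$$
This function solves (\ref{pde}) with the coefficients of $F$ multiplied by factors not exceeding $s^{\gamma_0}$.

\begin{Corollary}\label{Climit}
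Along some sequence $s\to0$, $u_s$ converges locally uniformly in $\{\Re\zeta>0\}\times\CC^n$, either to $0$ or to $a\zeta^{-p}$ with $a$ a root of (\ref{coef}).
\end{Corollary}

\begin{proof}
The function $g$ is homogeneous under the scaling, and it tends to $\Re\zeta$ locally uniformly as $K\to\infty$. By Lemma \ref{Lbound} and Montel's theorem, $u_s$ has limit points $U$ as $s\to0$, and they satisfy $|U|\le K_0(\Re\zeta)^{-p}$ in $\{\Re\zeta>0\}\times\CC^n$. By Liouville's theorem $U$ does not depend on $w$, so it solves (\ref{ode}). By Lemma \ref{Lode}(a), $U=0$ or $U=a(\zeta+c)^{-p}$. The set of limit points is closed and invariant under $U\mapsto R^pU(R\zeta)$, which replaces $c$ by $c/R$. In the second case it therefore contains $a\zeta^{-p}$.
\end{proof}

\section{Continuation of the solution around the singularity}

We now show that closeness to $a\zeta^{-p}$ forces an exact singularity. The root $-1$ of $\Pi$ corresponds to a displacement of the singularity, and it is the only mode that grows as the singularity is approached. We remove it on each scale by correcting the singular surface.

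For small $\omega=(\omega',\omega_t)\in\CC^n$, let $a(\omega)$ be the root of (\ref{coef}) for the covector $(1,-\omega')$ with $a(0)=a$. Let $y^*(\omega)\in\CC^m$ be the Cauchy data of $a(\omega)\xi^{-p}$ at $\xi=1$.

\begin{Lemma}\label{Lstab}
Suppose that $u_s\to a\zeta^{-p}$ along a sequence as in Corollary \ref{Climit}. There is $h_0>0$ such that the following holds for all small $s$ in the sequence. There is a holomorphic function $\sigma$ in $|w|<1$, with $|\sigma|<h_0/4$, such that $u_s$ continues from the point $(h_0,0)$ to
$$0<|\zeta-\sigma(w)|<2h_0,\qquad|\arg(\zeta-\sigma(w))|<3\pi,\qquad|w|<1,$$
and there $u_s=(\zeta-\sigma)^{-p}\big(a(\nabla\sigma)+O(|\zeta-\sigma|^\gamma)\big)$.
\end{Lemma}

\begin{proof}
\emph{Step 1: the ODE.} Let $\Phi(\xi)$ solve the profile equation for the covector $(1,-\omega')$, with data $y$ at $\xi=1$. Put $\epsilon=|y-y^*(\omega)|$. By Lemma \ref{Lode}(b), the solution of the linearized equation with data $y-y^*(\omega)$ can be written uniquely as
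$$c\,p\,a(\omega)\xi^{-p-1}+Z(\xi),$$
where $Z$ is a combination of functions $\xi^{\lambda-p}\log^k\xi$ with $\Re\lambda>2\gamma$. The coefficient $c=c(\omega,y)$ is holomorphic, and for some $C_1$,
$$|c|\le C_1\epsilon,\qquad|\xi^{p+i}Z^{(i)}(\xi)|\le C_1\xi^{2\gamma}\epsilon\quad(0<\xi\le1,\ i<m).$$
Fix $\vartheta\in(0,1/4)$ with $C_1\vartheta^\gamma\le1/2$, and let
$$X=\{\vartheta/4\le|\xi|\le4,\ |\arg\xi|\le4\pi\}.$$
From now on, constants may depend on $\vartheta$, but not on $h_0$, $s$ or the index $k$ below. For small $\omega$ and $\epsilon$ we have $\Phi=a(\omega)(\xi-c)^{-p}+Z+O(\epsilon^2)$ on $X$. Therefore
\begin{equation}\label{contract}
\big|\vartheta^{p+i}\Phi^{(i)}(\vartheta+c)-y_i^*(\omega)\big|\le\tfrac12\vartheta^\gamma\epsilon+C\epsilon^2\qquad(i<m).
\end{equation}

\emph{Step 2: induction on the scale.} Put $h_k=h_0\vartheta^k$, $R_0=2$ and $R_{k+1}=R_k-2h_k^{1/2}$. For small $h_0$ all $R_k$ exceed $1$. We construct holomorphic functions $\sigma_k$ in $|w|<R_k$, with $|\nabla\sigma_k|\le\sum_{i<k}h_i^{1/2}$, and we continue $u_s$ to a neighborhood of the surface $\zeta=\sigma_k(w)+h_k$. The inductive hypothesis is
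\begin{equation}\label{ind}
|y_k-y^*(\nabla\sigma_k)|\le h_k^\gamma,\qquad\text{where }\ y_k(w)=\big(h_k^{p+i}\partial_\zeta^iu_s(\sigma_k(w)+h_k,w)\big)_{i<m}.
\end{equation}
Once $h_0$ is fixed, this holds for $k=0$ with $\sigma_0=0$, if $s$ is small.

Assume (\ref{ind}) and write $h=h_k$. For $|w_0|<R_{k+1}$ set
$$v(\xi,W)=h^pu_s\big(\sigma_k(w)+h\xi,\,w\big),\qquad w=w_0+hW.$$
Then $h\partial_\zeta$ becomes $\partial_\xi$, and $h\partial_w$ becomes $\partial_W-\nabla\sigma_k(w)\partial_\xi$. Multiply the equation by $h^{p+m}$ and divide by the coefficient of $\partial_\xi^mv$, which is close to $A(\nu)$. The result has the form (\ref{ck}), with data $y_k(w)$. The terms coming from $u_t$ have coefficients $O(h^{m-1})$, and those from $F$ have coefficients $O(h^{\gamma_0})$.

Let $L$ be given by Lemma \ref{Lck} for the set $X$, the equation $A(\partial)v+N[v]=0$ and the solution $a\xi^{-p}$. The point $w_0$ is at distance at least $2h^{1/2}$ from the boundary of $|w|<R_k$. So, in $|W|<L$, Cauchy's estimates show that $\nabla\sigma_k$ and $y_k$ vary by $O(h^{1/2})$, and that the $W$-derivatives of $\nabla\sigma_k$ are $O(h^{1/2})$.

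Our problem is thus within $O(h^{2\gamma})$ of the frozen problem in which $u_t$ and $F$ are dropped, $\nabla\sigma_k$ is replaced by $\omega=\nabla\sigma_k(w_0)$, and the data are $y=y_k(w_0)$. The solution of the frozen problem is the function $\Phi$ of Step 1. For small $h_0$, Lemma \ref{Lck} applies to both problems, and gives
\begin{equation}\label{ring}
v(\xi,0)=\Phi(\xi)+O(h^{2\gamma})=a(\omega)\xi^{-p}+O(h^\gamma)\qquad(\xi\in X).
\end{equation}
The solutions obtained for different $w_0$ continue the same germ. Together they continue $u_s$ to $\{(\zeta-\sigma_k(w))/h\in X,\ |w|<R_{k+1}\}$.

Define $\sigma_{k+1}=\sigma_k+h\,c(\nabla\sigma_k,y_k)$. Then $|\sigma_{k+1}-\sigma_k|\le C_1h^{1+\gamma}$ in $|w|<R_k$. Hence $|\nabla\sigma_{k+1}-\nabla\sigma_k|\le Ch^{1/2+\gamma}\le h^{1/2}$ in $|w|<R_{k+1}$. The components of $y_{k+1}(w_0)$ are $\vartheta^{p+i}\partial_\xi^iv(\vartheta+c,0)$. By (\ref{contract}), (\ref{ring}) and Cauchy's estimates in $\xi$,
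$$|y_{k+1}-y^*(\nabla\sigma_{k+1})|\le\tfrac12\vartheta^\gamma h^\gamma+Ch^{2\gamma}\le h_{k+1}^\gamma,$$
provided $h_0$ is small. This completes the induction.

\emph{Step 3: the limit.} In $|w|<1$ the $\sigma_k$ converge to a holomorphic function $\sigma$, with $\sigma-\sigma_k=O(h_k^{1+\gamma})$ and $\nabla\sigma-\nabla\sigma_k=O(h_k^{1/2})$. For small $h_0$, the $k$-th step therefore continues $u_s$ to the region
$$\vartheta h_k/2<|\zeta-\sigma|<2h_k,\qquad|\arg(\zeta-\sigma)|<3\pi,\qquad|w|<1,$$
where (\ref{ring}) gives the stated estimate. As $\vartheta<1/4$, only consecutive regions overlap. Their intersection is connected and contains the surface $\zeta=\sigma_{k+1}+h_{k+1}$, near which the two continuations coincide. So they define one holomorphic function on the whole sector.
\end{proof}

\begin{Lemma}\label{Lpsi}
In Lemma \ref{Lstab}, $u_s$ has an expansion (\ref{psi}) in the sector $0<|\xi|<h_0$, $|\arg\xi|<2\pi$, $|w|<1/2$, where $\xi=\zeta-\sigma(w)$.
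\end{Lemma}

\begin{proof}
Write $u_s=\xi^{-p}(a(\nabla\sigma)+v)$ and $\theta=\xi\partial_\xi$. In the variables $(\xi,w)$, the operator $\partial_w$ becomes $\partial_w-\nabla\sigma\,\partial_\xi$. Multiply the equation by $\xi^{p+m}$. The terms of $A(\partial)u+N[u]$ in which the new $\partial_w$ does not act form the profile equation for the covector $\nabla_z\xi$. Every other term carries a factor $\xi^b$, where $b$ belongs to a finite set $G\subset(2\gamma,\infty)$ determined by the equation. By Lemma \ref{Lode}(b),
$$\Pi(\theta)v=R[v].$$
Here $R$ is a polynomial in the $\theta^i\partial_w^\beta v$. Its coefficients are holomorphic in $w$, multiplied by powers $\xi^b$ with $b\in G\cup\{0\}$, and the terms with $b=0$ are at least quadratic.

Let $\Lambda$ be the additive semigroup generated by $G$ and the roots of $\Pi$ other than $-1$. By a \emph{psi-sum} we mean a finite sum of terms $c(w)\xi^\lambda\log^i\xi$ with $\lambda\in\Lambda$ and $c$ holomorphic. Psi-sums are $O(|\xi|^\gamma)$.

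Suppose that $v$ is a psi-sum plus $O(|\xi|^\tau)$, with $\tau\ge\gamma$. This holds for $\tau=\gamma$. In any slightly smaller sector the same is true of the $\theta^i\partial_w^\beta v$, so $R[v]$ is a psi-sum plus $O(|\xi|^{\tau+\gamma})$. Choose $\tau'\in(\tau+\gamma/2,\tau+\gamma)$ different from the real parts of the roots of $\Pi$.

If $(\theta-\lambda)f=O(|\xi|^{\tau'})$, then $f=c(w)\xi^\lambda+O(|\xi|^{\tau'})$. To see this, integrate $\partial_\xi(\xi^{-\lambda}f)$ from $0$ if $\Re\lambda<\tau'$, and from a fixed point otherwise. Terms $\xi^\lambda\log^i\xi$ on the right side are integrated explicitly. Inverting the factors of $\Pi(\theta)$ in turn, we find that $v$ is a psi-sum plus $c(w)\xi^{-1}+O(|\xi|^{\tau'})$. Since $v$ is bounded, $c=0$. Repeating the argument, and shrinking the sector by summable amounts, gives (\ref{psi}).
\end{proof}

\noindent{\bf Proof of Lemma \ref{key}.}
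Take the sequence of Corollary \ref{Climit}. If the limit is $0$, apply Lemma \ref{Lck} to $u_s$, with $(\xi,W)=(\zeta,w)$, $v^*=0$ and $X=\{|\xi-1|\le2\}$. For small $s$ it continues $u_s$ to a neighborhood of the origin, which is then an ordinary point.

Otherwise apply Lemma \ref{Lstab}. For small $s$, $u_s$ is holomorphic near the segment $(0,h_0]\times\{0\}$. Its continuation tends to infinity at $\zeta=\sigma(0)$, so $\sigma(0)\notin(0,h_0]$. If $\sigma(0)\ne0$, the closed segment lies in the sector of Lemma \ref{Lstab}, and the origin is ordinary. If $\sigma(0)=0$, it is a Painlev\'e point by Lemma \ref{Lpsi}. \qed

\section{Properties of $\delta(t)$ and choice of the set $E$}

Let $u$ be as in Theorem \ref{T1}. Each point of $I$ is the center of a complex disc $D$ such that $u$ is holomorphic in $\{|\Im z|<\delta_0\}\times D$ for some $\delta_0>0$. For $t\in D$, let $\delta_*(t)$ be the supremum of those $y$ for which $u$ extends holomorphically to the product of $\{|\Im z|<y\}$ and a neighborhood of $t$. Thus $u$ is holomorphic in the open set
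$$\Omega=\{(z,t):\ t\in D,\ |\Im z|<\delta_*(t)\}.$$
We first exclude entire solutions.

\begin{Lemma}\label{Lentire}
A periodic solution of (\ref{pde}) that is holomorphic in $\CC^n\times D$ does not depend on $z$.
\end{Lemma}

\begin{proof}
Let $D=\{|t|<2\rho\}$. For $s\ge2$ put
$$M(s)=1+\max\{|u|:\ |\Im z|\le s,\ |t|\le\rho(1-1/s)\}.$$
We claim that for some constants $C$ and $b$, and all $0<h\le1$,
\begin{equation}\label{growth}
M(s)^q\le C(s/h)^bM(s+h)^{q-1}.
\end{equation}
Write (\ref{pde}) as $N[u]=G$, where $G$ has degree at most $q-1$. By Cauchy's estimates, $G$ and its $z$-derivatives up to order $n+1$ obey a bound of the form on the right of (\ref{growth}), on the set defining $M(s)$.

In case (I), expand $u^q$ in a Fourier series on each torus $\Im z=y$. The mean is independent of $y$, hence bounded. The other coefficients are those of $G$ divided by $B(ik)$, which is bounded away from zero. This gives (\ref{growth}).

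In case (II), let $M_0$ be the maximum of $|u|$ for real $z$ and $|t|\le\rho$. Fix $t$, and let $|u(\cdot,t)|$ attain its maximum over $|\Im z|\le s$ at a point with $\Im z=s\bfe$, $|\bfe|=1$. We may assume that this maximum exceeds $\e M_0$. At that point $\nabla u=-i\kappa u\,\bfe$ with $\kappa$ real. The function $y\mapsto\log\max_x|u(x+iy\bfe,t)|$ is convex, so $\kappa\ge1/s$. Hence $|G|=|B(\nabla u)|\ge c|u|^2/s^2$ there, and (\ref{growth}) follows.

Iterate (\ref{growth}) with $h=2^{-1},2^{-2},\dots$. Since $M(s+1)$ is finite and $(q-1)/q<1$, we get $\log M(s)\le C\log s$. Therefore $\hat u_k(t)=0$ for $k\ne0$ and $|t|<\rho/2$, and so for all $t\in D$.
\end{proof}

\begin{Lemma}\label{Lsub}
The function $-\delta_*$ is subharmonic in $D$ and is not identically $-\infty$.
\end{Lemma}

\begin{proof}
This is Hartogs' classical argument. The functions $|k|^{-1}\log|\hat u_k(t)|$ are subharmonic and locally uniformly bounded above. So the upper semicontinuous regularization $v$ of their upper limit, as $|k|\to\infty$, is subharmonic or identically $-\infty$ \cite[\S3.4]{Ra}.

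If $\delta_*(t_1)>y$, then $|\hat u_k(t)|\le C\e^{-y|k|}$ near $t_1$, so $v(t_1)\le-y$. If $v(t_1)<-y$, Hartogs' lemma \cite[Theorem 1.6.13]{Ho} gives $|\hat u_k(t)|\le\e^{-y|k|}$ for large $|k|$, uniformly near $t_1$, so $\delta_*(t_1)\ge y$. Thus $v=-\delta_*$.

If $\delta_*\equiv\infty$, then by Lemma \ref{Lentire} and analyticity in $t$, $u$ is independent of $x$ on all of $I$. This was excluded.
\end{proof}

\begin{Lemma}\label{Lholder}
Let $v\not\equiv-\infty$ be subharmonic in a disc, and let $0<\alpha<1$. For $t_0$ outside a set of $\alpha$-dimensional Hausdorff measure zero, $v(t_0)$ is finite and $v(t)\le v(t_0)+C(t_0)|t-t_0|^\alpha$ near $t_0$.
\end{Lemma}

\begin{proof}
Locally $v$ is a harmonic function plus $\int\log|t-\tau|\,d\mu(\tau)$, with $\mu$ a finite positive measure. Let $\mu_\rho$ be the measure of the disc of radius $\rho$ about $t_0$. By the Vitali covering lemma, the set of $t_0$ where $\limsup_{\rho\to0}\rho^{-\alpha}\mu_\rho>M$ has $\alpha$-dimensional measure at most $C\|\mu\|/M$. So outside a null set we have $\mu_\rho\le C(t_0)\rho^\alpha$ for all $\rho$. At such a point the potential is finite. With $h=|t-t_0|$, its increment is at most
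$$\int\log\Big(1+\frac h{|t_0-\tau|}\Big)d\mu(\tau)=\int_0^\infty\frac{h\,\mu_\rho}{\rho(\rho+h)}\,d\rho\le C'h^\alpha.\qedhere$$
\end{proof}

\begin{Lemma}\label{Lgood}
Let $\alpha>1/m$ and $\delta=\delta_*(t_0)<\infty$. Suppose that $\delta_*(t)\ge\delta-C|t-t_0|^\alpha$ for complex $t$ near $t_0$. Then each $(z_0,t_0)$ with $|\Im z_0|=\delta$ is ordinary or a Painlev\'e point, and not all are ordinary. Moreover $\delta(t_0)=\delta$, and $\delta_*$ is Lipschitz in a complex neighborhood of $t_0$.
\end{Lemma}

\begin{proof}
In the coordinates at $z_0$ we have, near the origin,
\begin{equation}\label{tube}
|\Im z|\le\delta-\Re\zeta+C|z'|^2.
\end{equation}
In $\cone(K,\varepsilon)$, both $|z'|^2$ and $|t-t_0|^\alpha$ are $o(\Re\zeta)$, because $m\alpha>1$. Hence $\cone(K,\varepsilon)\subset\Omega$ for small $\varepsilon$, and Lemma \ref{key} applies.

Let $\mathcal S$ be the set of points $(z,t)$ such that $u$ continues, in all variables, along the closed vertical segment ending at $(z,t)$. This set is open, and the continuations define a single holomorphic function on it. If all boundary points were ordinary, then by compactness modulo periods $\mathcal S$ would contain a wider tube times a neighborhood of $t_0$. This contradicts the definition of $\delta_*$. So there is a Painlev\'e point. Since $u(\cdot,t_0)$ is unbounded there, $\delta(t_0)=\delta$.

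For a Painlev\'e point $z_*$, fix a small $h>0$ and then $\rho_*\ll h$. For $t$ near $t_0$ put
$$\Sigma_*(t)=\{z:\ \zeta=\sigma(z',t-t_0),\ |z'|\le\rho_*\}.$$
We make two observations.

(1) $\Sigma_*(t)$ does not meet the tube $|\Im z|<\delta_*(t)$. Indeed, its translate by $h$ in $\zeta$ lies well inside that tube. If a point of $\Sigma_*(t)$ were also inside, then by convexity so would be the segment joining it to its translate. But $u$ is unbounded on this segment. In particular (\ref{tube}) gives $\Re\sigma(z',0)\le C|z'|^2$, so $\nabla_{z'}\sigma(0)=0$.

(2) Let $(z,t)$ be close enough to $(z_*,t_0)$, and suppose that its vertical segment avoids $\Sigma_*(t)$. Then $(z,t)\in\mathcal S$, and $u$ is given there by the continuation in Definition \ref{defP}. Indeed, apart from its final piece of length $h$, the segment lies well inside the tube. Along the final piece $|z'|\le\rho_*$, and $\Re\xi$ decreases strictly from a positive value. Hence $|\arg\xi|<3\pi/2$ on it.

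Modulo periods, cover the boundary $|\Im z|=\delta$ by $\mathcal S$ and finitely many neighborhoods as in (2). Let $\varrho(t)$ be the minimum of $|\Im z|$ over the corresponding sets $\Sigma_*(t)$. This function is Lipschitz, and $\varrho(t_0)=\delta$. By (1), $\delta_*(t)\le\varrho(t)$. By (2), for $t$ near $t_0$, every point with $|\Im z|<\varrho(t)$ lies in $\mathcal S$. Hence $\delta_*=\varrho$ near $t_0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T1}.}
Let $E$ be the set of $t\in I$ having no complex neighborhood in which $\delta_*$ is finite and Lipschitz. It is relatively closed. By Lemmas \ref{Lsub}, \ref{Lholder} and \ref{Lgood}, it has $\alpha$-dimensional measure zero for every $\alpha\in(1/m,1)$. At each $t_0\notin E$ the hypothesis of Lemma \ref{Lgood} holds with $\alpha=1$. This gives the remaining assertions about $\delta$ and the boundary points.

The last statement is standard, and we recall Angenent's argument \cite{An}. For real $(\kappa,y)$ near $(1,0)$, the function $v(x,s)=u(x+sy,t_1+\kappa s)$ solves
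$$v_s=\kappa\big(A(\partial)v+N[v]+F[v]\big)+y\cdot\nabla v,\qquad v(\cdot,0)=u(\cdot,t_1).$$
For complex $(\kappa,y)$ near $(1,0)$ this problem is still parabolic, and all terms but the first have order less than $m$. Picard iteration in a high Sobolev space converges for a short time, uniformly in $(\kappa,y)$ and locally uniformly in $t_1$. So $v$ is holomorphic in $(\kappa,y)$. It follows that $u$ is real-analytic near $(x,t_1+s)$ for small $s>0$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{C1}.}
(a) Near a Painlev\'e point, observation (2) gives $|u|=(|a|+o(1))|\xi|^{-p}$ in the tube. By (1), $a$ is a root of (\ref{coef}) with $\nu=i\bfe$, and $|\xi|\ge d$ when $|\Im z|\le\delta-d$. Equality is attained on the vertical segment. Since $u$ is bounded near ordinary points, compactness gives the limit.

(b) For $n=1$, observation (2) shows that the singular points on the line are isolated. The one at $z_*$ moves along $z_*+i\sigma(t-t_0)$. The set $\mathcal Z$ is nonempty by conjugation symmetry.

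The function $u(\cdot,t)$ extends slightly below $\Im z=-\delta$, except on vertical slits descending from $\mathcal Z$. Move the contour defining $\hat u_k$ downwards. Near $z_*$ we have $z=z_*+i\xi$. Up to exponentially smaller terms, this point contributes
$$\frac{\e^{-ikz_*}}{2\pi i}\int u\,\e^{k\xi}d\xi,$$
taken over a truncated Hankel contour about the negative axis. Insert (\ref{psi}), with enough terms to make the remainder bounded. The remainder is estimated on the two sides of the slit. For the other terms we use
$$\frac1{2\pi i}\int\xi^{-s}\e^{k\xi}d\xi=\frac{k^{s-1}}{\Gamma(s)}$$
and its $s$-derivatives. This gives (\ref{spec}).

(c) Here the roots of $\Pi$ are $-1$, $6$ and $(13\pm i\sqrt{71})/2$, and $G$ consists of integers. Put $Y=z-z_*(t)$. Substituting (\ref{psi}) in the equation shows that there are no logarithms for $\lambda<6$, and that the polar part is $120Y^{-3}+\frac{60}{19}Y^{-1}$.

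At $\lambda=6$ the forcing is the residue of $u_t+(u^2/2+u_x+u_{xxx})_x$, computed from the preceding terms. It equals the time derivative of $60/19$, so no logarithm arises there either. The two complex roots are simple and unforced. Therefore
$$u=\frac{120}{Y^3}+\frac{60}{19\,Y}+(\text{a polynomial in }Y)+O(|Y|^{7/2}).$$
The polynomial contributes nothing to the Hankel integral, and (c) follows. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T2}.}
Cover $\mathcal R$ by countably many bidiscs $\Delta\times D$. For each of them and each $z_1\in\Delta\cap(\QQ+i\QQ)$, let $R(t)$ be the supremum of those $\rho$ for which $u$ extends to the product of $\{|z-z_1|<\rho\}$ and a neighborhood of $t$. As in Lemma \ref{Lsub}, with Taylor coefficients in place of Fourier coefficients, $-\log R$ is subharmonic or identically $-\infty$. Let $E'_\alpha$ be the union of the countably many null sets given by Lemma \ref{Lholder}, and let $E'=\bigcap_{1/m<\alpha<1}E'_\alpha$.

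Let $t\notin E'$ and $R(t)<\infty$. At a point of the circle $|z-z_1|=R(t)$, take $\zeta$ along the inward normal. As in Lemma \ref{Lgood}, Lemma \ref{key} applies, and not all points of the circle are ordinary. The Painlev\'e points are isolated on the circle, hence finite in number. It follows that $R(t)$ is the radius of convergence of $u(\cdot,t)$ at $z_1$, which is also true if $R(t)=\infty$. So the whole disc of convergence lifts to $\mathcal R$.

Any continuation of $u(\cdot,t)$ can be carried out by a finite chain of discs of convergence with rational centers. By induction it stays in $\mathcal R$, and this proves the first assertion. Along a path ending at a singularity the radii of convergence tend to zero, which gives the second. \qed

\section{Appendix: Solutions of the profile equation in a half-plane}

We prove Lemma \ref{Lode}. Put $V=U^{(l)}$. In part (a), $A(\nu)V^{(r)}+B(\nu)V^q$ is a polynomial that tends to $0$ as $\Re\zeta\to\infty$, so it vanishes. Multiplying $V$ by a constant, we obtain
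\begin{equation}\label{red}
V^{(r)}=(-1)^r(p_0)_rV^q,\qquad p_0(q-1)=r,\qquad q\,(p_0)_r=(p_0+1)_r.
\end{equation}
By Cauchy's estimates, $|V^{(k)}|\le C_k(\Re\zeta)^{-p_0-k}$.

\subsection{Linearization at the power solution}

For a perturbation $Z=\zeta^{\lambda-p}$ of $a\zeta^{-p}$, direct substitution gives
$$\Pi(\lambda)=(\lambda-p)^l\,\pi(\lambda)\prod_{i=0}^{j-1}(\lambda-p_0-r-i),\qquad\pi(\lambda)=(p_0-\lambda)_r-(p_0+1)_r.$$
The polynomial $\pi$ has the root $-1$, and for even $r$ also the root $2p_0+r$. For $r=3$ and $r=4$ there remains a real quadratic factor. Its roots have sum $3p_0+4$ and $2p_0+3$ respectively, and their product is positive because $\pi(0)<0$. So they have positive real part. This proves (b).

\subsection{A bound for half-plane solutions}

From now on we write $p$ for $p_0$, and $x=\Re\zeta$. Let $V\not\equiv0$, and put
$$M=\sup x^p|V|,\qquad\mu=M^{q-1}.$$

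\begin{Lemma}\label{Lmu}
If $r=3$, then $\mu<4$. If $r=4$ and $q\le5$, then $\mu<7/3$.
\end{Lemma}

\begin{proof}
Equation (\ref{red}) and the number $M$ are invariant under $V\mapsto R^pV(R\zeta+iy)$. Passing to a normal limit, we may assume that $|V(1)|=M$. (This normalization is familiar from the theory of Bloch functions.) Put $\phi=V/V(1)$ and $h=(\zeta-1)/2$. Define $f$ in the unit disc by
$$\phi(\zeta)=(1+h)^{-2p}f\Big(\frac h{1+h}\Big).$$
Then $f(0)=1$ and $|f(\tau)|\le(1-|\tau|^2)^{-p}$. Comparing expansions at $0$, we see that the Taylor coefficients of $f$ satisfy $f_1=0$ and $|f_2|\le p$.

Wiener's inequality states that $|b_k|\le1-|b_0|^2$, $k\ge1$, for the coefficients of a holomorphic function bounded by $1$ in the disc. Apply it to $(3/4)^pf(\tau/2)$. Since $p\le4$, convexity in $p$ gives
$$|f_3|\le8\big[(4/3)^p-(3/4)^p\big]\le2p\big[(4/3)^4-(3/4)^4\big]<6p.$$
At $\zeta=1$ we have
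\begin{gather*}
\phi'=-p,\qquad\phi''=\tfrac12\big(p(2p+1)+f_2\big),\\
\phi'''=-\tfrac12p(p+1)(2p+1)-\tfrac32(p+1)f_2+\tfrac34f_3.
\end{gather*}
For $r=3$, (\ref{red}) gives $(p)_3\,\mu=|\phi'''(1)|\le(p)_3+\frac92p$. Hence $\mu\le1+\frac94<4$.

For $r=4$ we use the first integral $V'V'''-\frac12V''^2=(p)_4V^{q+1}/(q+1)$. Its constant vanishes because $V$ decays. At $\zeta=1$ it gives
\begin{align*}
\tfrac12p^2(p+1)(p+3)\,\mu
&=\Big|\tfrac18p^2(2p+1)(2p+3)+\tfrac14p(4p+5)f_2-\tfrac18f_2^2-\tfrac34pf_3\Big|\\
&\le\tfrac12p^2(p+1)(p+3)+\tfrac{19}4p^2.
\end{align*}
Since $q\le5$ means $p\ge1$, we get $\mu\le1+\frac{19}{16}<\frac73$.
\end{proof}

\subsection{Proof of Lemma \ref{Lode}(a)}

Consider
$$J=pVV''-(p+1)V'^2=-p^2V^{2+1/p}\big(V^{-1/p}\big)''.$$
It suffices to show that $J\equiv0$. For then $V^{-1/p}$ is locally a linear function, nonconstant because $V$ decays. Thus $V$ is a multiple of $(\zeta+c)^{-p}$, with $\Re c\ge0$, and $U$ is recovered by $l$ integrations from infinity.

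For $r=1$, $J=0$ by substitution. For $r=2$ it follows from the first integral $V'^2=p^2V^{q+1}$. For $r=3$ and $r=4$ we use the fact that $J$ solves a linear equation. Put
$$Q=(p+1)_rV^{q-1},\qquad\kappa=(p)_r,\qquad s=2p+2.$$
Then $|Q|\le(p+1)_r\,\mu\,x^{-r}$ and $J^{(k)}=O(x^{-s-k})$. In both cases
$$J'=pVV'''-(p+2)V'V''.$$

\emph{The case $r=3$.} Using (\ref{red}) we find
$$J''=-(p+1)\kappa V^qV'-(p+2)V''^2,\qquad J'''=QJ.$$
Let $H=\sup x^s|J|$, which is finite. Integrate three times along horizontal rays to infinity. This gives
$$H\le\frac{(p+1)_3}{(s)_3}\,\mu H=\frac{p+3}{4(2p+3)}\,\mu H\le\frac\mu4H.$$
By Lemma \ref{Lmu}, $H=0$.

\emph{The case $r=4$.} Now (\ref{red}) gives
\begin{align*}
J''&=p\kappa V^{q+1}-2V'V'''-(p+2)V''^2,\\
J'''&=(2p+2)\kappa V^qV'-(2p+6)V''V''',\\
J^{(4)}&=(2p+2)QV'^2-4\kappa V^qV''-(2p+6)V'''^2,\\
J^{(5)}&=(2p+2)Q'V'^2+4pQ\,(V'V''-VV''').
\end{align*}
Since $pQ'V=4QV'$, the last line can be written as
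$$J^{(5)}=-2(QJ)'-2QJ'.$$
Let $H=\sup x^{s+1}|J'|$, so that $|J|\le H/(sx^s)$. Four integrations along horizontal rays give
$$H\le\frac{2(p+1)_4\,\mu H}{(s+1)_3}\Big(\frac1s+\frac1{s+4}\Big)=\frac{(p+2)(p+4)}{(2p+3)(2p+5)}\,\mu H\le\frac37\,\mu H,$$
where the last inequality uses $p\ge1$. By Lemma \ref{Lmu}, $H=0$. Hence $J\equiv0$, and the proof is complete. \qed

\end{document}
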